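# Division rings of generalized power series: a rank criterion and the one-relator case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a left-ordered group, the series with well-ordered support form a module over the group ring, but in general not a ring. Dubrovin conjectured that the rational operators on this module form a division ring. For Conradian orders this is the existence problem for Hughes-free division rings. We prove that a locally indicable group has such division rings for all its crossed products if and only if these crossed products satisfy the rank condition. Among locally indicable groups, the property is preserved by finite graphs of groups with arbitrary edge groups, and it passes up from co-amenable subgroups. For every torsion-free one-relator group, the division ring exists and is universal. In particular, group algebras of one-relator groups are coherent over every field.

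## 1. Introduction

### 1.1 The problem

Blute, Cockett, Jacqmin and Scott [BCJS] show that the artinian and narrow subsets of a poset form a finiteness space. For a strictly ordered monoid, its linearization is Ribenboim's ring of generalized power series. For a bi-ordered group this is the Hahn–Malcev–Neumann division ring. We ask when a division ring survives if the order is invariant on one side only.

Throughout, $E$ is a division ring and $R=E*G=\bigoplus_{g\in G}E\bar g$ is a crossed product, for example a group algebra. For $H\le G$ put $R_H=E*H$. Let $\Gamma$ be the group of units $e\bar g$ with $e\in E^\times$, and call $g$ the *degree* of $e\bar g$.

Given a left-invariant total order on $G$, let $V$ be the space of series $\sum v_g$, with $v_g\in E\bar g$, whose support is well ordered. This is the linearization of the finiteness space of the ordered set $G$. The ring $R$ acts faithfully on $V$ from the left. The *Dubrovin ring* is the smallest subring of $\operatorname{End}(V)$ that contains $R$ and is closed under inverses whenever they exist. Dubrovin conjectured that it is a division ring; see [Du] and [JL, §2].

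A *division $R$-ring* is a homomorphism $R\to D$ whose image generates the division ring $D$. Write $D_H$ for the division subring generated by the image of $R_H$.

- $D$ is *Linnell* if, for every $H\le G$, elements $\bar g$ from distinct cosets $Hg$ are left linearly independent over $D_H$. The case $H=1$ says that $R$ embeds in $D$.
- $D$ is *universal* if the rank of each matrix over $R$ is at least as large over $D$ as over any other division $R$-ring.

A group is *locally indicable* if each nontrivial finitely generated subgroup maps onto $\mathbb Z$. Equivalently, it has a Conradian left order. For such $G$, we call $D$ *Hughes-free* if representatives of $H/N$ are left independent over $D_N$ whenever $H$ is finitely generated and $H/N\cong\mathbb Z$. We use two known theorems.

**(H)** (Hughes [Hu].) A Hughes-free division $R$-ring is unique up to $R$-isomorphism.

**(G)** (Gräter [Gr, Theorem 8.1, Corollary 8.3].) If it exists, it is Linnell, and it is $R$-isomorphic to the Dubrovin ring of every Conradian order.

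A locally indicable group is *Hughes-free embeddable* if all its crossed products have Hughes-free division rings. It is a *Lewin group* if these are also universal. Jaikin-Zapirain [J] conjectured that all locally indicable groups have both properties.

### 1.2 Previous results

Hughes-free division rings exist for bi-orderable groups, by Malcev and Neumann. They exist for group algebras of all locally indicable groups in characteristic zero, by Jaikin-Zapirain and López-Álvarez [JLA], whose proof uses von Neumann algebras.

Fisher and Sánchez-Peralta [FS] treated arbitrary crossed products of locally indicable groups that are virtually compact special or 3-manifold groups. They also embedded crossed products of graphs of Hughes-free embeddable groups in division rings, without obtaining Hughes-freeness. Fisher, Gardam and Sánchez-Peralta [FGS] give a combination theorem for edge groups that are retracts of the vertex groups or inject into their first homology.

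For torsion-free one-relator groups, Lewin and Lewin [LL] embedded the group algebra in a division ring. Jaikin-Zapirain and Linton [JL] proved that the group algebra is coherent in characteristic zero, and reduced the general case to the existence of a Hughes-free ring. By [FS] and the preprints [O], that ring exists when the group has no Baumslag–Solitar subgroup.

Known Lewin groups include free-by-cyclic, residually torsion-free nilpotent and amenable locally indicable groups [J], and locally indicable 3-manifold groups [S2].

### 1.3 New results

**Theorem A.** *Let $G$ be any group. If every crossed product $E*G$ has a homomorphism to a division ring, then every crossed product $E*G$ has a Linnell division ring.*

A ring satisfies the *rank condition* if an equation $XY=I_n$, with $X$ of size $n\times r$, forces $r\ge n$.

**Theorem B.** *For a locally indicable group $G$ the following are equivalent.*

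1. *Every crossed product $E*G$ satisfies the rank condition.*
2. *Every $E*G$ is stably finite.*
3. *Every $E*G$ embeds in a division ring.*
4. *$G$ is Hughes-free embeddable.*
5. *The Dubrovin ring is a division ring for every $E*G$ and every Conradian order.*

**Theorem C.**

1. *Let $G$ be the fundamental group of a finite graph of groups with Hughes-free embeddable vertex groups. Then every $E*G$ has a Linnell division ring. If $G$ is locally indicable, it is Hughes-free embeddable.*
2. *A locally indicable group with a Hughes-free embeddable co-amenable subgroup, for instance one of finite index, is Hughes-free embeddable.*
3. *If $G$ is locally indicable and subgroup separable, then $K[G]$ has a Hughes-free division ring for every field $K$.*

**Theorem D.** *Let $G$ be a finitely generated torsion-free one-relator group, and let $R=E*G$ be any crossed product.*

1. *$R$ has a Hughes-free division ring $D$. Thus Dubrovin's conjecture holds for every Conradian order on $G$.*
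2. *$R$ is left and right coherent.*
3. *If a matrix $X$ over $R$ has rank $\rho$ over $D$, then for some $k$ the matrix $X\oplus I_k$ factors through $R^{\rho+k}$.*

*Consequently $D$ is universal and $G$ is a Lewin group.*

Part 3 says that $R$ is a pseudo-Sylvester domain. This was known for free-by-cyclic groups [HL]. To my knowledge, part 3 and universality are new even for $\mathbb Q[G]$.

One-relator groups with torsion have coherent group algebras over every field [JL, §1.2]. Hence **$K[G]$ is coherent for every finitely generated one-relator group $G$ and every field $K$.**

We do not prove the conjecture for all locally indicable groups. Theorem B reduces its existence part to the rank condition.

The main idea is to enlarge $E$ by commuting variables on which $G$ acts. These variables separate cosets, and they make the twist by any homomorphism $H\to\mathbb Z$ an inner automorphism. Vandermonde matrices then replace the operator algebras.

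## 2. Adjoining commuting variables

Consider all pairs $p=(H,\varphi)$, where $H\le G$ is finitely generated and $\varphi:H\to\mathbb Z$ is a homomorphism, possibly zero. Let $A$ be the multiplicative abelian group with generators $q$ and $x_{p,g}$ for $g\in G$, and relations
$$x_{p,gh}=q^{\varphi(h)}x_{p,g}\qquad(h\in H).$$
It is free abelian on $q$ together with one generator for each $p$ and each coset $gH$. The group $G$ acts on $A$ by $g'\cdot q=q$ and $g'\cdot x_{p,g}=x_{p,g'g}$.

Let $E(A)$ be the Ore division ring of the group ring $E[A]$. Let $\bar g$ act on $E$ as it does in $R$, and on $A$ as $g$. Keeping the cocycle of $R$ gives a crossed product
$$\widetilde R=E(A)*G\supseteq R .$$
The element $q$ is central in $\widetilde R$, and $A$ is central in $E(A)$. Put $x_p=x_{p,1}$. Every homogeneous unit $\gamma$ of $\widetilde R$ of degree $h\in H$ satisfies
$$x_p^{-1}\gamma x_p=q^{\varphi(h)}\gamma. \tag{1}$$

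**Lemma 2.1.** *Let $\widetilde R\to U$ be a homomorphism to a nonzero ring. If $D\subseteq U$ is a division subring generated by the image of $R$, then $D$ is Linnell.*

*Proof.* Suppose $\sum_{i=1}^m d_i\bar g_i=0$, with $d_i\in D_H$ and the cosets $Hg_i$ distinct. By shrinking $H$ we may assume that it is finitely generated. By (1), the element $x=x_{(H,0)}$ commutes with $R_H$, and therefore with $D_H$.

The elements $y_i=\bar g_i^{-1}x\bar g_i=x_{(H,0),g_i^{-1}}$ of $A$ are distinct. Multiplying the relation on the left by $x^j$ gives
$$\sum_i d_i\bar g_i\,y_i^{\,j}=0\qquad(0\le j<m).$$
The Vandermonde matrix $(y_i^j)$ is invertible over the commutative subfield of $E(A)$ generated by $A$. Hence every $d_i$ is zero. ∎

**Proof of Theorem A.** The crossed product $\widetilde R$ maps to a division ring $U$. Apply Lemma 2.1 to the division subring generated by the image of $R$. ∎

## 3. From the rank condition to a division ring

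### 3.1 Rank functions

A *Sylvester rank function* assigns a nonnegative real number to each matrix over a ring, subject to
$$\operatorname{rk}0=0,\qquad \operatorname{rk}1=1,\qquad \operatorname{rk}(XY)\le\min(\operatorname{rk}X,\operatorname{rk}Y),$$
$$\operatorname{rk}\begin{pmatrix}X&Z\\0&Y\end{pmatrix}\ge \operatorname{rk}(X\oplus Y)=\operatorname{rk}X+\operatorname{rk}Y .$$
We use Schofield's theorem: such a function extends to the universal localization at any set of square matrices of full rank ([Sch, Theorem 7.4]; see also [Li]).

The next lemma is general background; compare [HuL].

**Lemma 3.1.** *A ring $S$ satisfying the rank condition maps to a ring $U$ with a Sylvester rank function such that:*

- *(U1) nonzero elements have positive rank;*
- *(U2) square matrices of full rank are invertible.*

*Central elements of $S$ remain central in $U$.*

*Proof.* Let $\preceq$ be the preorder on matrices generated by $PXQ\preceq X$ and $X\oplus Y\preceq M$, where $M=\left(\begin{smallmatrix}X&Z\\0&Y\end{smallmatrix}\right)$. It is compatible with $\oplus$.

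Let $s(X)$ be the largest $k$ such that $I_k=PXQ$ for some $P,Q$. Put $\bar s(X)=\sup_j s(X^{\oplus j})/j$. The rank condition gives $\bar s(I_n)=n$.

We claim that $\bar s$ is monotone. Only the second kind of relation needs checking. Suppose $I_k=P_1XQ_1+P_2YQ_2$, and let $J$ be the nilpotent $m\times m$ Jordan block. Then
$$(P_1\otimes J,\;P_2\otimes I)(M\otimes I)\binom{Q_1\otimes J^T}{Q_2\otimes I}
=P_1XQ_1\otimes JJ^T+P_1ZQ_2\otimes J+P_2YQ_2\otimes I .$$
The first $m-1$ block rows and columns form a unitriangular matrix. So $s(M^{\oplus m})\ge(m-1)s(X\oplus Y)$. Applying this to direct powers of $M$ and letting $m\to\infty$ proves the claim.

Matrices up to $\preceq$-equivalence form a commutative monoid. Its Grothendieck group is preordered, with order unit $[1]$. If $[1]\le0$, then $1\oplus W\preceq W$ for some $W$. This gives $I_m\preceq W\preceq I_n$ for a fixed $n$ and all $m$, contradicting the claim. By the Hahn–Banach theorem for ordered groups [GH], there is a positive homomorphism to $\mathbb R$ sending $[1]$ to $1$. It is a Sylvester rank function.

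Now invert all square matrices of full rank, extend the rank function, and repeat countably often. Take the direct limit and factor out the ideal of elements of rank zero. These operations preserve centrality. ∎

### 3.2 Rational series and their values

In this subsection and the next we fix the following data:

- a ring $U$ with a Sylvester rank function satisfying (U1) and (U2);
- a nonzero element $q$ of a central subfield $F$, not a root of unity;
- an inner automorphism $\theta$ of $U$.

Put $U_i=\{u:\theta(u)=q^iu\}$, so that $U_iU_j\subseteq U_{i+j}$. We assume that $U_1$ contains a unit $\tau$.

**Lemma 3.2.** *Let $M$ be an $n\times n$ matrix over $U_1$, and let $c$ be a row and $b$ a column over $U_0$.*

1. *$I-M$ is invertible.*
2. *If $cM^ib=0$ for all $i\ge0$, then $c(I-M)^{-1}b=0$.*

*Proof.* (1) The matrices $\theta^j(I-M)=I-q^jM$ all have the same rank $\rho$. The polynomials $1-q^jz$, for $1\le j\le m$, are pairwise coprime in $F[z]$. Their diagonal matrix is therefore equivalent over $F[z]$ to $\operatorname{diag}(1,\dots,1,\prod_j(1-q^jz))$. Substituting $M$ for $z$ gives $m\rho\ge(m-1)n$. Since $m$ is arbitrary, $\rho=n$. Apply (U2).

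(2) Put $a=c(I-M)^{-1}b$. The hypothesis and the finite geometric series give
$$c(I-q^jM)^{-1}\cdot M^ib=q^{-ij}\theta^j(a)\qquad(0\le i,j<m).$$
Regard both sides as $m\times m$ matrices with row index $j$. The left side factors through $U^n$. The right side is $\operatorname{diag}(\theta^j(a))$ times an invertible Vandermonde matrix. Hence $m\operatorname{rk}(a)\le n$ for all $m$. Apply (U1). ∎

We now work in $U((z))\times U$, with $z$ central. We call the two coordinates of an element its *series* and its *value*. For $u\in U_i$ put $\hat u=(uz^i,u)$, and use the same notation for matrices.

Let $\mathcal L_0$ consist of the elements $\hat c(I-\hat M)^{-1}\hat b$, with $c,M,b$ as in Lemma 3.2. Put $\mathcal L=\bigcup_{k\ge0}\hat\tau^{-k}\mathcal L_0$.

**Lemma 3.3.** *$\mathcal L$ is a ring containing every $\hat u$. An element with zero series has zero value. An element whose lowest nonzero coefficient is a unit of $U$ is a unit of $\mathcal L$.*

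*Proof.* Direct sums show that $\mathcal L_0$ is closed under addition. The product of the elements given by $(c,M,b)$ and $(c',M',b')$ is given by
$$(c,\,0),\qquad\begin{pmatrix}M&bc'M'\\0&M'\end{pmatrix},\qquad\binom{bc'b'}{b'} .$$
Moreover $\mathcal L_0$ contains $\hat U_0$ and $\hat\tau$, and it is invariant under conjugation by $\hat\tau^{\pm1}$. This proves the first assertion. The second is Lemma 3.2(2).

For the third, we may take $y=\hat c(I-\hat M)^{-1}\hat b$. If its lowest nonzero coefficient is $u=cM^kb$, then $y=\hat c\hat M^k(I-\hat M)^{-1}\hat b$. After multiplying by $\hat u^{-1}$ and replacing $c$ by $u^{-1}cM^k$, we may assume $k=0$ and $cb=1$. Then
$$y=1+\hat c\hat M(I-\hat M)^{-1}\hat b,\qquad
y^{-1}=1-\hat c\hat M(I-\hat M+\hat b\hat c\hat M)^{-1}\hat b .$$
The matrix $M-bcM$ has entries in $U_1$. So the last expression is defined and lies in $\mathcal L$. ∎

### 3.3 Weights of rational expressions

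The following weight is a simplified form of the complexity of Hughes and of Dicks, Herbera and Sánchez [DHS]. The strategy of proving invertibility by induction through leading coefficients comes from [JLA].

Fix a homomorphism $R\to U$. We define *terms* $e$, with their values $v(e)\in U$, recursively:

- $1$ is a term;
- if $e_1,e_2$ are terms and $\gamma\in\Gamma$, then $e_1+\gamma e_2$ and $e_1e_2$ are terms;
- if $e$ is a term and $v(e)$ is a unit, then $e^{-1}$ is a term.

The elements $\gamma$ occurring in a term are its *parameters*. Using the natural sum $\oplus$ and natural product $\otimes$ of ordinals, define
$$w(1)=1,\quad w(e_1+\gamma e_2)=w(e_1)\oplus w(e_2),\quad w(e_1e_2)=w(e_1)\otimes w(e_2),\quad w(e^{-1})=\omega^{\omega^{w(e)}}.$$
The two operations are commutative, satisfy the distributive law, and are strictly monotone on nonzero ordinals. The ordinals below $\omega^{\omega^\alpha}$ are closed under both.

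Let $D=\{\gamma\,v(e):\gamma\in\Gamma,\ e\text{ a term}\}$. For $0\ne a\in D$, let $w(a)$ be the least weight of a term $e$ with $a\in\Gamma v(e)$. Put $w(0)=0$.

Conjugating all parameters by an element of $\Gamma$ conjugates the value and preserves the weight. We also have
$$\gamma a+\gamma'b=\gamma(a+\gamma^{-1}\gamma'b),\qquad
\gamma a\gamma'b=\gamma\gamma'(\gamma'^{-1}a\gamma')b,\qquad
(\gamma a)^{-1}=\gamma^{-1}(\gamma a^{-1}\gamma^{-1}).$$
Hence $D$ is a subring containing the image of $R$ and closed under the inverses that exist in $U$. Furthermore
$$w(\gamma a)=w(a),\quad w(a+b)\le w(a)\oplus w(b),\quad w(ab)\le w(a)\otimes w(b),\quad w(a^{-1})\le\omega^{\omega^{w(a)}}. \tag{2}$$
These definitions do not depend on $\theta$.

**Lemma 3.4.** *Let $e$ be a term each of whose parameters lies in some $U_i$. Suppose that every nonzero element of $D$ of weight less than $w(e)$ is a unit. Then $e$ can be evaluated in $\mathcal L$ by substituting $\hat\gamma$ for each parameter $\gamma$. The result is $(\sum a_iz^i,v(e))$, where $a_i\in D$ and:*

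1. *$\bigoplus_{i\in I}w(a_i)\le w(e)$ for every finite set $I$;*
2. *if some parameter is not in $U_0$, then $w(a_i)<w(e)$ for every $i$.*

*Proof.* Call a term *mixed* if some parameter is not in $U_0$. An unmixed term has constant series $v(e)$, and the assertions are clear.

For mixed $e$ we use induction on its construction. Subterms inherit the hypothesis. Let $a_i'$ and $a_i''$ denote the coefficients for $e_1$ and $e_2$.

*Case $e=e_1+\gamma e_2$, with $\gamma\in U_d$.* Here $a_i=a_i'+\gamma a''_{i-d}$. The inequalities (2) give assertion 1. They also give assertion 2 if $e_1$ or $e_2$ is mixed. Otherwise $d\neq0$, and each $a_i$ is $0$, $v(e_1)$ or $\gamma v(e_2)$. All of these have weight less than $w(e)$.

*Case $e=e_1e_2$.* Here $a_i=\sum_ja_j'a''_{i-j}$ is a finite sum, and assertion 1 follows from distributivity. Suppose $e_1$ is mixed; the other case is symmetric. Let $\mu<w(e_1)$ be the largest of the weights $w(a_j')$ in this sum. Then $w(a_i)\le\mu\otimes w(e_2)<w(e)$.

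*Case $e=e_1^{-1}$.* Since $v(e_1)\ne0$, the series of $e_1$ is nonzero by Lemma 3.3. Its lowest coefficient $u$ has weight less than $w(e_1)$, so it is a unit. Thus $e$ can be evaluated in $\mathcal L$.

Each $a_i$ is a finite sum of finite products of $u^{-1}$ and the elements $\pm a_j'$. These factors have weights below $w(e)=\omega^{\omega^{w(e_1)}}$. Both assertions follow because the ordinals below $w(e)$ are closed under $\oplus$ and $\otimes$. ∎

### 3.4 Proof of Theorem B

**Theorem 3.5.** *If $G$ is locally indicable and $\widetilde R$ satisfies the rank condition, then $R$ has a Hughes-free division ring.*

*Proof.* Take $\widetilde R\to U$ from Lemma 3.1, and define $D\subseteq U$ from $R$ as above. Suppose $D$ contains a nonzero nonunit of $U$. Choose one, $a$, of least weight. We may assume $a=v(e)$ and $w(a)=w(e)$.

Let $H$ be generated by the degrees of the parameters of $e$. If $H=1$, then $a\in E$, which is impossible. So there is a surjection $\varphi:H\to\mathbb Z$.

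Put $\theta(u)=x_p^{-1}ux_p$ with $p=(H,\varphi)$. By (1), the assumptions of §3.2 and Lemma 3.4 hold, and $e$ is mixed. The series of $e$ is nonzero because $a\neq0$. Its lowest coefficient has weight less than $w(a)$, so it is a unit. By Lemma 3.3, $a$ is a unit, a contradiction.

Thus $D$ is a division ring. By Lemma 2.1 it is Linnell, and hence Hughes-free. ∎

In Theorem B, this proves (1)⇒(4), since $\widetilde R$ is itself a crossed product of $G$. The implication (4)⇒(5) is (G). The implications (5)⇒(3)⇒(2)⇒(1) are immediate. ∎

## 4. Proof of Theorem C

**(1)** The combination theorem of [FS] states the following. If the vertex groups $G_v$ are locally indicable and each $E*G_v$ has a Hughes-free division ring, then $E*G$ embeds in a division ring. Here it applies to every crossed product of $G$. Now use Theorem A.

**(2)** Let $H$ be the subgroup. Co-amenability means that for every finite $S\subseteq G$ and $\varepsilon>0$ there is a finite nonempty $\Phi\subseteq G/H$ with $|S\Phi|\le(1+\varepsilon)|\Phi|$.

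Suppose $XY=I_n$ over $R$, with $Y$ of size $r\times n$ and supported in $S$. The right $R_H$-module $W_\Phi=\bigoplus_{gH\in\Phi}\bar gR_H$ is free of rank $|\Phi|$. The map $Y:W_\Phi^n\to W_{S\Phi}^r$ has a left inverse, namely $X$ followed by the coordinate projection. The rank condition for $R_H$ gives $n|\Phi|\le r|S\Phi|$. Letting $\varepsilon\to0$ gives $n\le r$. Apply Theorem B.

**(3)** We check the hypothesis of Theorem 3.5. Suppose $XY=I_n$ over $K(A)*G$, with inner dimension $r$. Clearing denominators gives $X'Y'=fI_n$ over $K[A_0\rtimes G]$, with $0\ne f\in K[A_0]$. Here $A_0$ is generated by $q$ and all the $x_{p,g}$ for finitely many pairs $p$.

Write $f$ as a Laurent polynomial in finitely many basis elements $x_{p,g}$, with coefficients in $K[q^{\pm1}]$. Choose a root of unity $\zeta\in\overline K$ at which some coefficient does not vanish, and let $m$ be its order.

By subgroup separability there is a normal subgroup $L$ of finite index in $G$ such that, for each of our pairs $p=(H,\varphi)$:

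- the cosets $gH$ occurring in $f$ remain distinct in $G/LH$;
- $\varphi(H\cap L)\subseteq m\mathbb Z$.

Take independent indeterminates $y_{p,s}$, where $s$ runs over representatives of $G/LH$. Define a character of $A_0$ by
$$\eta(q)=\zeta,\qquad \eta(x_{p,slh})=\zeta^{\varphi(h)}y_{p,s}\quad(l\in L,\ h\in H).$$
It is well defined and $L$-invariant, and $\eta(g\cdot f)\neq0$ for all $g\in G$. Extend it trivially over $L$ and induce to $A_0\rtimes G$. This gives a finite-dimensional representation over a field in which $f$ is invertible. Hence $n\le r$. ∎

## 5. HNN extensions and universal localization

For a division $R$-ring $D$, let $\Sigma$ be the set of square matrices over $R$ that are invertible over $D$. The universal localization $R_\Sigma$ is a local ring with residue division ring $D$ [C2, Chapter 7]. We say that $D$ *is a localization of $R$* if $R_\Sigma=D$.

**Proposition 5.1.** *Let a locally indicable group $G$ be an HNN extension of a Hughes-free embeddable group $B$. Let $D$ be the Hughes-free division ring of $R=E*G$. If $D_B$ is a localization of $R_B$, then $D$ is a localization of $R$.*

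Related results for group algebras are in [FS] and [S1]. The rest of this section is the proof.

Let $C\le B$ be the edge group, and let $t\in\Gamma$ lift the stable letter, so that $tR_Ct^{-1}\subseteq R_B$. The group $\Gamma$ is the corresponding HNN extension of the group of homogeneous units of $R_B$. So $R$ is obtained from $R_B$ by adjoining a unit $t$, subject only to the prescribed conjugation on $R_C$. The same holds for $\widetilde R$.

We will use the following observation twice. Suppose a ring $T$ contains division subrings $\Delta'\subseteq\Delta$ and a unit $t$ with $t\Delta't^{-1}\subseteq\Delta$. Define
$$\partial_T:T\otimes_{\Delta'}T\to T\otimes_\Delta T,\qquad a\otimes b\mapsto a\otimes b-at^{-1}\otimes tb. \tag{3}$$
If there is a derivation
$$\delta:T\to T\otimes_{\Delta'}T\quad\text{with}\quad\delta(\Delta)=0,\quad\delta(t)=t\otimes1, \tag{4}$$
then $\partial_T$ is injective, because $a\otimes b\mapsto-a\delta(b)$ is a left inverse.

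Derivations into $T$-bimodules extend through a universal localization $S\to T$. Indeed, they are homomorphisms to square-zero extensions of $T$, and a matrix that is invertible modulo a square-zero ideal is invertible.

### Step 1: a division ring for $\widetilde R$

In this section replace $A$ by $A\otimes\mathbb Z[1/2]$. Formula (1) and Lemma 2.1 remain valid. Squaring in $A$ now defines an automorphism $\sigma$ of $\widetilde R$ that fixes $R$ pointwise.

Let $\widetilde D_B$ be the Hughes-free division ring of $E(A)*B$, and let $\widetilde D_C$ be its division subring generated by $E(A)*C$. By (H), conjugation by $t$ extends to an embedding $\psi:\widetilde D_C\to\widetilde D_B$. Likewise $\sigma$ extends to $\widetilde D_B$, preserves $\widetilde D_C$, and commutes with $\psi$.

We follow the construction of [LL]. Take copies of $\widetilde D_B$ indexed by $\mathbb Z$. Form their ring coproduct $S_0$, identifying $c\in\widetilde D_C$ in copy $i+1$ with $\psi(c)$ in copy $i$.

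A coproduct of free ideal rings over a division ring is a free ideal ring [C1, §5.3]. So $S_0$ is a direct limit of free ideal rings, and hence a semifir. Inverting all full matrices over a semifir gives a division ring [C2, Chapter 7]. Call it $Q$. The shift extends to $Q$. Let $\widetilde D$ be the Ore division ring of the skew Laurent ring $Q[t^{\pm1}]$.

Thus $\widetilde D$ arises by two universal localizations from
$$S_0[t^{\pm1}]=\langle\widetilde D_B,\,t^{\pm1}\mid tct^{-1}=\psi(c),\ c\in\widetilde D_C\rangle .$$
The assignments (4), with $\Delta=\widetilde D_B$ and $\Delta'=\widetilde D_C$, respect these relations. Therefore $\partial_{\widetilde D}$ is injective.

There is a homomorphism $\widetilde R\to\widetilde D$. By Lemma 2.1 and (H), the division subring generated by $R$ is $D$. The automorphism $\sigma$ extends through the construction, fixing $t$. It therefore fixes $D$ pointwise.

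### Step 2: the fixed ring of $\sigma$ in $\widetilde D_C$ is $D_C$

First, the fixed ring in $E(A)$ is $E$. To see this, order $A$ and expand elements of $E(A)$ as Malcev–Neumann series. The support of a fixed series is closed under squares and square roots. Being well ordered, it is contained in $\{1\}$.

Now apply §§3.2–3.3 to the crossed product $E(A)*C$ and the division ring $U=\widetilde D_C$, with its usual rank. Let $a\ne0$ be fixed by $\sigma$. We show $a\in D_C$ by induction on $w(a)$.

Write $a=\gamma v(e)$ with $w(e)=w(a)$. After multiplying by a unit $\bar g^{-1}\in R_C$, we may assume $\gamma\in E(A)$. Let $H\le C$ be generated by the degrees of the parameters of $e$. If $H=1$, then $a\in E(A)$ and we are done.

Otherwise choose a surjection $\varphi:H\to\mathbb Z$, and take $\theta$ from (1). Lemma 3.4 gives $(f,a)\in\mathcal L$, where all coefficients of $f$ have weight less than $w(a)$. Applying $\sigma$ to $\gamma$ and to the parameters preserves their degrees, and gives $(\sigma f,a)\in\mathcal L$.

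Since $U$ is a division ring, Lemma 3.3 shows that every element of $\mathcal L$ with nonzero series is a unit. The element $(f-\sigma f,0)$ is not a unit, so $\sigma f=f$. By induction, all coefficients of $f$ lie in $D_C$.

By the definition of $\mathcal L$, there are $k\in\mathbb Z$ and matrices over $U$ with
$$f=z^kc(I-zM)^{-1}b,\qquad a=c(I-M)^{-1}b .$$
Let $n$ be the size of $M$. The columns $b,Mb,\dots,M^nb$ are right linearly dependent over $U$. So the system
$$\sum_{j=0}^n(cM^{i+j}b)\,d_j=0\qquad(i\ge0)$$
has a nonzero solution in $U$. Its coefficients lie in $D_C$, so it has a nonzero solution in $D_C$.

For this solution, $f\cdot\sum_jd_jz^{n-j}$ is a Laurent polynomial over $D_C$. Hence $f\in D_C(z)\subseteq U(z)$. Expand $f$ in powers of $z-1$. The expansion has coefficients in $D_C$, and its constant term is $a$ because $I-M$ is invertible. So $a\in D_C$.

### Step 3: $\partial_D$ is injective

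Here $\Delta=D_B$ and $\Delta'=D_C$. Elements $d_i\in D$ that are left independent over $D_C$ remain so over $\widetilde D_C$, by Artin's argument. Take a shortest relation $\sum a_id_i=0$ with $a_1=1$. Applying $\sigma$ and subtracting shows that every $a_i$ is fixed. By Step 2 they all lie in $D_C$, a contradiction.

Hence $D\otimes_{D_C}D$ embeds in $\widetilde D\otimes_{\widetilde D_C}\widetilde D$. Since $\partial_{\widetilde D}$ is injective, so is $\partial_D$.

### Step 4: conclusion

Let $L=R_\Sigma$, with maximal ideal $\mathfrak m$. By hypothesis, $R_B\to L$ extends to $D_B$. The assignments $\delta(R_B)=0$ and $\delta(t)=t\otimes1$ define a derivation $R\to L\otimes_{D_C}L$. It extends to $L$ and vanishes on $D_B$. So $\partial_L$ is injective.

In the cokernel of $\partial_L$, the class of $1\otimes1$ commutes with $R_B$ and $t$. It therefore commutes with $R$, and hence with $L$. Thus the sequence
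$$0\to L\otimes_{D_C}L\to L\otimes_{D_B}L\to L\to0$$
is exact. It splits as a sequence of right modules. Tensoring with $D$ on the right gives a free resolution of length one of the left $L$-module $D=L/\mathfrak m$.

It follows that $\mathfrak m$ is projective. By Kaplansky's theorem on local rings it is free. The same resolution gives
$$D\otimes_L\mathfrak m\cong\operatorname{Tor}_1^L(D,D)=\ker\partial_D=0.$$
Therefore $\mathfrak m=0$. ∎

## 6. One-relator groups

Let $G$ be a finitely generated torsion-free one-relator group. We use three known facts.

- $G$ is locally indicable (Brodskii [Br]).
- There is a chain $G=G_0>G_1>\dots>G_l=1$ of such groups, in which $G_i$ is an HNN extension of $G_{i+1}$ over a finitely generated free group. This is the Magnus hierarchy in the form of Masters and Linton [Lin].
- For each field $k$ there is an exact sequence $0\to kG\to kG^d\to kG\to k\to0$ of left modules (Lyndon [Ly]). The first map is right multiplication by the row of Fox derivatives, which is therefore nonzero.

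Induction along the chain, using Theorem C(1) and Proposition 5.1, proves Theorem D(1). It also shows that
$$D=R_\Sigma. \tag{5}$$

### 6.1 Coherence

This subsection adapts the argument of [JL] to crossed products.

**Lemma 6.1.** *$R$ has global dimension at most two, and $\operatorname{Tor}_2^R(-,D)=0=\operatorname{Tor}_2^R(D,-)$.*

*Proof.* Let $k$ be the prime field of $E$, and let $N$ be a left $R$-module. Tensor Lyndon's sequence over $k$ with $N$, using the diagonal action. Since $kG\otimes_kN\cong R\otimes_EN$, this is a free resolution of $N$ of length two.

Let $M$ be a right $R$-module. The resolution identifies $\operatorname{Tor}_2^R(M,N)$ with the common kernel of the Fox derivatives on $M\otimes_EN$, where $G$ acts by $(m\otimes n)h=m\bar h\otimes\bar h^{-1}n$.

By (G), the map $d\mapsto d\cdot1$ embeds the left $R$-module $D$ in the series module $V$ of a Conradian order. The map $m\otimes v\mapsto(g\mapsto mv_g)$ embeds $M\otimes_EV$ in the functions $G\to M$ with well-ordered support. Injectivity follows by choosing an $E$-basis of $M$. The action becomes $(\xi h)(g)=\xi(hg)$.

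Let $\xi\ne0$ have least support element $s$, and let $0\ne f=\sum f_hh\in kG$. Choose $h_0\in\operatorname{supp}f$ with $h_0^{-1}s$ least. Every other $h\in\operatorname{supp}f$ satisfies $hh_0^{-1}s<s$. Hence
$$(\xi f)(h_0^{-1}s)=f_{h_0}\xi(s)\ne0 .$$
So $\operatorname{Tor}_2^R(M,D)=0$. The statements on the other side follow by passing to opposite rings, since Hughes-freeness is left–right symmetric. ∎

**Lemma 6.2.** *The kernel $P$ of any map $R^m\to R^n$ of left modules is finitely generated and projective, and $D\otimes_RP\to D^m$ is injective. The same holds for right modules.*

*Proof.* Projectivity and injectivity follow from Lemma 6.1, applied to the cokernel. Write $P$ as a summand of a free module $R^{(I)}$. Finitely many elements of $P$ span $D\otimes_RP\subseteq D^{(I)}$, and they involve only finitely many coordinates. Since $R\subseteq D$, all of $P$ lies in those coordinates. Thus $P$ is a summand of a finitely generated free module. ∎

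This proves Theorem D(2).

### 6.2 Projective modules

The next lemma is Waldhausen's argument [W].

**Lemma 6.3.** *Every finitely presented left $R$-module has a finite resolution by finitely generated free modules. In particular, finitely generated projective modules are stably free.*

*Proof.* We show that the property passes from $R_B$ and $R_C$ to $R$, when $G$ is an HNN extension of $B$ over $C$ and $R$ is coherent. Starting from the trivial group, this gives the result first for finitely generated free groups and then along the hierarchy.

The Bass–Serre tree has vertices $Bg$, and edges $Cg$ joining $Bg$ to $Btg$. For a finite subtree $Y$ put $V_Y=\bigoplus_{Bg\in Y}R_B\bar g$ and $W_Y=\bigoplus_{Cg\in Y}R_C\bar g$. Formula (3) and multiplication give a sequence
$$0\to R\otimes_{R_C}W_Y\to R\otimes_{R_B}V_Y\to R\to0 .$$
In the bases $\bar g^{-1}\otimes\bar g$ this is the augmented chain complex of $Y$, so it is exact.

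Let $N$ be finitely presented. By coherence there is an exact sequence $R^{n_2}\to R^{n_1}\to R^{n_0}\to N\to0$. Choose finite subtrees $Y_2,Y_1,Y_0$ successively, so that the differentials carry $V_{Y_i}^{n_i}$ into $V_{Y_{i-1}}^{n_{i-1}}$, and likewise for $W$.

We obtain a short exact sequence of three-term complexes. The complex $R^{n_\bullet}$ has $H_1=0$, so the homology sequence ends with
$$0\to R\otimes_{R_C}N_C\to R\otimes_{R_B}N_B\to N\to0,$$
where $N_B$ and $N_C$ are finitely presented. Induce finite free resolutions of $N_B$ and $N_C$, and take the mapping cone. ∎

### 6.3 Universality

A given matrix is defined over a countable sub-crossed product $E_0*G$, which generates a Hughes-free division subring of $D$. To prove Theorem D(3), we may therefore assume that $R$ is countable.

For a finitely presented left module $N$ put
$$b_i(N)=\dim_D\operatorname{Tor}_i^R(D,N),\qquad\chi(N)=b_0(N)-b_1(N).$$
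These numbers are finite by coherence. By Lemma 6.1, $\chi$ is additive on short exact sequences, and $b_1(N')\le b_1(N)$ for every finitely generated $N'\subseteq N$.

Call $N$ *nonnegative* if all its finitely generated submodules have $\chi\ge0$. Modules with $b_1=0$ are nonnegative. By coherence and additivity, extensions of nonnegative modules are nonnegative.

**Lemma 6.4.** *Let $N$ be finitely presented and nonnegative. There is a sequence $N=N_0\to N_1\to\cdots$ of finitely presented modules whose direct limit is a $D$-module, and whose maps induce isomorphisms on $\operatorname{Tor}^R_*(D,-)$. Moreover $b_1(N)=0$.*

*Proof.* For $S\in\Sigma$ of size $n$, the module $Q_S=R^n/R^nS$ has $b_0=b_1=0$. Given a column $v\in N^n$, consider two operations.

(i) Adjoin to $N$ a column $y$ of generators, with relations $Sy=v$. The result is an extension $0\to N\to N'\to Q_S\to0$.

(ii) If $Sv=0$, pass to $N'=N/T$, where $T$ is generated by the entries of $v$. Since $T$ is a quotient of $Q_S$, we have $b_0(T)=0$. Since $\chi(T)\ge0$, we also have $b_1(T)=0$.

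In both cases $N'$ is finitely presented and nonnegative, and $N\to N'$ induces isomorphisms on $\operatorname{Tor}^R_*(D,-)$.

By countability, we can perform these operations in a sequence so that every pair $(S,v)$ arising at any stage is eventually treated. Each $S\in\Sigma$ then acts bijectively on columns over the limit $N_\infty$. By (5), $N_\infty$ is a $D$-module, and so it is a direct sum of copies of $D$.

Apply this first to $N=R$. The limit is nonzero, because $D\otimes_R-$ is preserved. Its $\operatorname{Tor}_1^R(D,-)$ vanishes. Hence $\operatorname{Tor}_1^R(D,D)=0$. For general $N$ it follows that
$$\operatorname{Tor}_1^R(D,N)\cong\operatorname{Tor}_1^R(D,N_\infty)=0. \qquad ∎$$

**Proof of Theorem D(3).** Let $X$ be an $m\times n$ matrix of rank $\rho$ over $D$. Put $N=R^n/R^mX$, so that $b_0(N)=n-\rho$.

Every finitely generated submodule of $N$ has $\chi\ge-b_1(N)$. Choose one, $T$, with $\chi(T)$ least. Then $N/T$ is nonnegative, so $b_1(N/T)=0$ by Lemma 6.4.

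We claim that $b_0(T)=0$. Otherwise $T$ maps nontrivially to $D$, and hence to the limit of the sequence $R=R_0\to R_1\to\cdots$ given by Lemma 6.4. Since $T$ is finitely presented, this map factors through some $R_j$. Let $I$ be the image of $T$ in $R_j$.

We have $b_1(I)\le b_1(R_j)=0$. We also have $b_0(I)>0$, because $I$ maps nontrivially to a $D$-module. Thus $\chi(I)>0$. The kernel of $T\to I$ is finitely generated by coherence, and its $\chi$ is smaller than $\chi(T)$. This contradiction proves the claim.

It follows that $b_0(N/T)=n-\rho$. Let $P$ be the kernel of $R^n\to N/T$. It is finitely presented and contains $R^mX$. Since $b_1(N/T)=0$, it satisfies $b_0(P)=\rho$.

Dualize a finite presentation $R^{v}\to R^{u}\to P\to0$. This exhibits $P^*=\operatorname{Hom}_R(P,R)$ as the kernel of a map $R^u\to R^v$ of right modules. By Lemma 6.2, $P^*$ is finitely generated projective, and $P^*\otimes_RD$ embeds in the kernel of $D^u\to D^v$. That kernel has dimension $b_0(P)=\rho$.

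Thus $P^{**}$ is finitely generated projective, with $b_0(P^{**})\le\rho$. By Lemma 6.3, there is a $k$ such that $P^{**}\oplus R^k$ is free of rank at most $\rho+k$. Since $R^n$ is reflexive, $X$ factors as
$$R^m\to P\to P^{**}\to R^n .$$
Hence $X\oplus I_k$ factors through $R^{\rho+k}$.

Finally, over any division $R$-ring this factorization shows that $X$ has rank at most $\rho$. So $D$ is universal. ∎
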